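# Non-existence of linear liftings for non-complete probability spaces in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract**: We prove in ZFC that the product measure on the Borel sets, or on the Baire sets, of $[0,1]^A$ has no linear lifting when $|A|\geq\aleph_3$. If $2^{\aleph_0}\geq\aleph_3$, the same is true of Lebesgue measure on the Borel sets of $[0,1]$. Both results remain true when positivity of the lifting is weakened to boundedness, and in neither can $\aleph_3$ be replaced by $\aleph_2$.

Mathematics Subject Classification. Primary: 28A51. Secondary: 03E05, 03E15.

## §1 Introduction

Shelah **[S 83]** constructed a model of ZFC in which Lebesgue measure has no Borel lifting. Burke and Shelah **[BS 92]** obtained the corresponding result for linear liftings, and deduced that in their model no power $[0,1]^A$ has a Borel linear lifting. Both models satisfy $\mathfrak c=\aleph_2$, where $\mathfrak c=2^{\aleph_0}$. In the other direction, under CH every probability space whose measure algebra has cardinality at most $\aleph_2$ has a lifting (Mokobodzki and Fremlin; see **[F**, 535E**]**). Carlson, Frankiewicz and Zbierski **[CFZ 94]** showed that a Borel lifting for Lebesgue measure is also consistent with $\mathfrak c=\aleph_2$. Geschke **[G 02]** proved that the filtrations behind these constructions do not exist in complete Boolean algebras of cardinality greater than $\aleph_2$.

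Two questions were left open: whether ZFC proves that some probability space has no lifting, and whether Lebesgue measure can have a Borel lifting when $\mathfrak c\geq\aleph_3$. (See **[S 00**, Question 7.5**]** and **[F**, 341Z, 535Z**]**.) We answer both, by showing that liftings for $[0,1]^A$ fail to exist whenever the measure algebra has more than $\aleph_2$ elements.

**1.1 Definitions**

1. For a probability space $(Y,\mathcal B,\nu)$, possibly non-complete, $L^\infty(Y,\mathcal B,\nu)$ is the space of bounded $\mathcal B$-measurable real functions. Functions which agree a.e. are not identified.

2. A *bounded lifting* is a linear map $\rho$ of $L^\infty(Y,\mathcal B,\nu)$ into itself such that, for some constant $M$ and all $f,g$:

   (a) if $f=g$ a.e., then $\rho(f)=\rho(g)$;

   (b) $\rho(f)=f$ a.e.;

   (c) $\sup|\rho(f)|\leq M\sup|f|$.

3. A *linear lifting* is a positive linear map satisfying (a), (b) and $\rho(1)=1$. It is a bounded lifting with $M=1$. A *lifting* is a multiplicative linear lifting.

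4. In a product of compact metric spaces, the *Baire* sets are the members of the product $\sigma$-algebra. A Baire measurable real function depends on only countably many coordinates.

Our result is the following theorem of ZFC.

**1.2 Theorem** *Let $A$ be a nonempty set with $\max(|A|,\mathfrak c)\geq\aleph_3$. Let $\mathcal B$ be the Borel or the Baire $\sigma$-algebra of $[0,1]^A$, and let $\nu$ be the usual Radon product measure, restricted to $\mathcal B$. Then $L^\infty([0,1]^A,\mathcal B,\nu)$ has no bounded lifting.*

**1.3 Corollary**

1. *There is a probability space with no linear lifting, and hence no lifting.*
2. *If $\mathfrak c\geq\aleph_3$, then Lebesgue measure on the Borel sets of $[0,1]$ has no linear lifting. Moreover, the functions vanishing a.e. form an uncomplemented subspace of the Banach space of bounded Borel functions.*
3. *Under CH, $[0,1]^A$ has a Borel lifting, or a Borel linear lifting, if and only if $|A|\leq\aleph_2$.*

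[Proof: For 1, take $A=\omega_3$. For 2, take $|A|=1$, and note that if $\pi$ is a bounded projection onto the null functions, then $f\mapsto f-\pi(f)$ is a bounded lifting. For 3, combine theorem 1.2 with the Mokobodzki–Fremlin theorem.]

Part 2 implies the consistency statement **[BS 92**, Theorem 1.2**]**. Together with the earlier results, it shows that a Borel linear lifting for Lebesgue measure exists if $\mathfrak c=\aleph_1$, may or may not exist if $\mathfrak c=\aleph_2$, and does not exist if $\mathfrak c\geq\aleph_3$.

**1.4 Examples** The proof also rules out bounded liftings in the following situations.

1. Haar measure on the Borel or Baire sets of $\{0,1\}^A$, where $A$ is infinite and $\max(|A|,\mathfrak c)\geq\aleph_3$.

2. The Borel sets of $2^\omega$ modulo the meager sets, when $\mathfrak c\geq\aleph_3$. Here the meager ideal can be replaced by any proper $\sigma$-ideal which contains the singletons and has a complete quotient algebra. (See 2.12.)

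Condition (c) cannot be omitted from the theorem, since a Hamel basis always yields a linear map satisfying (a) and (b).

**1.5 Problem** Does the Proper Forcing Axiom imply that Lebesgue measure has no Borel linear lifting?

## §2 Proof of theorem 1.2

We fix a set $I$ and subsets $D_\xi\subseteq I$ $(\xi<\omega_3)$ as follows.

*Case I*: $\mathfrak c\geq\aleph_3$. Let $I=\omega$, and let the $D_\xi$ be infinite sets with pairwise finite intersections.

*Case II*: $\mathfrak c\leq\aleph_2$. Let $I=\omega_3\times\omega$ and $D_\xi=\{\xi\}\times\omega$.

Each $D_\xi$ carries its natural order of type $\omega$. Let $\Omega=2^I$, and let $\Delta$ be the dense set of points of $\Omega$ having only finitely many nonzero coordinates. Put $\varepsilon=1/100$.

**2.1 Definition** A *system* is a family $\langle p_x:x\in\Omega\rangle$ of finitely additive real-valued functions on $\mathcal P(\Delta)$ such that:

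(S1) $p_x(\Delta)=1$ for all $x$, and $x\mapsto p_x(E)$ is Borel for each $E\subseteq\Delta$.

(S2) For each $E\subseteq\Delta$, we have $p_x(E)\geq-\varepsilon$ for all but countably many $x$.

(S3) If $U$ is a clopen neighborhood of $x$ which depends only on coordinates in a single $D_\xi$, then $p_x(\Delta\setminus U)\leq\varepsilon$.

The theorem follows from the next two lemmas.

**2.2 Main Lemma** *There is no system.*

**2.3 Lemma** *If one of the spaces in theorem 1.2 has a bounded lifting, then there is a system.*

We prove the main lemma first, and lemma 2.3 in 2.10–2.13.

**2.4 Proof of the main lemma**

We will attach a function $m_P\colon\Delta\to\omega$ to each triple $P$ of distinct ordinals below $\omega_3$. When $P$ is sufficiently independent of $Q$, the set $\{m_P\geq m_Q\}$ has small $p_x$-mass at generic points $x$ of a suitable closed set. In $\omega_3$ there is room for a cycle of three triples, each independent of the next. This is contradictory, because the three corresponding sets cover $\Delta$.

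A *letter* is an eventually zero function $\omega\to\{0,\dots,9\}$. Fix a bijection between the letters and the triples $(k,a,b)$ with $k<\omega$ and $a,b<10$, and say that a letter *codes* the corresponding triple. A *word* is a sequence $u=\langle u_n:n<|u|\rangle$ of letters, where $|u|\leq\omega$. A triple of words $(u,v,w)$ is *lawful* if, whenever $j<|w|$ and $w_j$ codes $(k,a,b)$, we have
$$u_n(j)=a\quad\text{or}\quad v_n(j)=b\qquad\text{for every $n$ with }k\leq n<\min(|u|,|v|).$$
Lawfulness passes to initial segments, and any failure of it is witnessed by finite initial segments. A lawful triple $(u,v,w)$ of finite words has the following properties.

(L1) Each of the three words can be lengthened by one letter, leaving the other two unchanged, so that the triple stays lawful. For $w$, any letter coding a triple $(k,a,b)$ with $k\geq|u|$ will do. [For $u$, use a letter whose value at each $j<|w|$ is the digit $a$ coded by $w_j$. For $v$, use the digits $b$.]

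(L2) If $|u|=|v|$, then the triple stays lawful when just one of $u,v$ is extended, in any way.

For each $\xi<\omega_3$, label the elements of $D_\xi$ with letters so that every letter is used infinitely often. For $x\in\Omega$, let $w_\xi(x)$ be the word which lists, in order, the labels of those $l\in D_\xi$ with $x(l)=1$.

A *team* is an ordered triple $P=(\alpha,\beta,\gamma)$ of distinct ordinals below $\omega_3$. We also write $P$ for its underlying set. Let
$$T_P=\{x\in\Omega:(w_\alpha(x),w_\beta(x),w_\gamma(x))\text{ is lawful}\}.$$
This is a closed set. For $s\in\Delta$, let $m_P(s)$ be the largest $m$ such that the finite words $w_\alpha(s),w_\beta(s),w_\gamma(s)$ all have length at least $m$, and their initial segments of length $m$ form a lawful triple.

Let $Q$ be a team, $\xi\notin Q$ and $j<\omega$. Partition $\Delta$ into sets $E^{\xi,Q}_{j,a}$ $(a<10)$ as follows. Given $s\in\Delta$, let $n=m_Q(s)-1$. If $0\leq n<|w_\xi(s)|$, put $s$ into the piece with $a=w_\xi(s)_n(j)$. Otherwise put it into the piece with $a=0$.

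Suppose now that $\langle p_x:x\in\Omega\rangle$ is a system. By (S1), the ten sets
$$B^{\xi,Q}_{j,a}=\{x\in\Omega:p_x(E^{\xi,Q}_{j,a})\leq1/10\}\qquad(a<10)$$
are Borel and cover $\Omega$. Below, the index $i$ is read modulo 3.

**2.5 Main Claim** *There are disjoint teams $P_i=(\alpha_i,\beta_i,\gamma_i)$, $i<3$, with the following property. Suppose that $X_0,X_1,X_2$ are Borel sets covering $\Omega$ and that $Z\subseteq\Omega$ is countable. Then there are $i<3$, $j,k<\omega$, $a,b<10$ and $x\in X_i\setminus Z$ such that, writing $Q=P_{i+1}$:*

(A) *$x\in B^{\alpha_i,Q}_{j,a}\cap B^{\beta_i,Q}_{j,b}$.*

(B) *The letter $w_{\gamma_i}(x)_j$ exists and codes $(k,a,b)$. Also $x\in T_Q$, and $|w_\xi(x)|>\max(j,k)$ for each $\xi\in Q$.*

Let us deduce the main lemma from the claim. No $s$ satisfies $m_{P_0}(s)<m_{P_1}(s)<m_{P_2}(s)<m_{P_0}(s)$. Hence $\Delta$ has a partition $W_0,W_1,W_2$ such that $m_{P_i}\geq m_{P_{i+1}}$ on $W_i$. The Borel sets $X_i=\{x:p_x(W_i)\geq1/3\}$ cover $\Omega$.

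Let $\mathcal E$ be the countable algebra of subsets of $\Delta$ generated by the sets $W_i$, the sets $E^{\xi,P_{i+1}}_{j,a}$ with $\xi\in P_i$, and the traces of the clopen sets depending on a single $D_\xi$ with $\xi\in P_0\cup P_1\cup P_2$. By (S2) there is a countable $Z$ such that $p_x\geq-\varepsilon$ on $\mathcal E$ for all $x\notin Z$. For such $x$, and for sets in $\mathcal E$,
$$W\subseteq E_1\cup\dots\cup E_6\quad\text{implies}\quad p_x(W)\leq\sum_{l=1}^6\bigl(p_x(E_l)+\varepsilon\bigr).\tag{1}$$
[Partition $W$ into sets $E_l'\subseteq E_l$ belonging to $\mathcal E$, and use $p_x(E_l\setminus E_l')\geq-\varepsilon$.]

Take $i,j,k,a,b,x$ as in the claim. For $\xi\in Q$, choose a clopen neighborhood $U_\xi$ of $x$, depending only on $D_\xi$, which fixes the first $\max(j,k)+1$ letters of $w_\xi$. Similarly choose $U_{\gamma_i}$ fixing the first $j+1$ letters of $w_{\gamma_i}$.

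Suppose that $s\in W_i$ lies in all four neighborhoods. By (B),
$$m_{P_i}(s)\geq m_Q(s)>\max(j,k).$$
Thus the initial segments of length $m_Q(s)$ of $w_{\alpha_i}(s),w_{\beta_i}(s),w_{\gamma_i}(s)$ exist and form a lawful triple, and $w_{\gamma_i}(s)_j$ codes $(k,a,b)$. Lawfulness at $j$ and $n=m_Q(s)-1$ gives $s\in E^{\alpha_i,Q}_{j,a}\cup E^{\beta_i,Q}_{j,b}$.

So $W_i$ is covered by these two sets together with the four sets $\Delta\setminus U_\xi$. From (1), (A) and (S3) we get
$$\tfrac13\leq p_x(W_i)\leq\tfrac2{10}+4\varepsilon+6\varepsilon=\tfrac3{10},$$
a contradiction.

**2.6 Proof of main claim 2.5**

We use a topological form of almost disjoint coding **[JS 70]**. A *stem* is a finite partial function $\sigma$ from $I$ to $2$ whose domain meets every $D_\xi$ in an initial segment. Every finite partial function extends to a stem, and the union of two compatible stems is a stem.

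Let $\sigma^0\in\Delta$ be the extension of $\sigma$ by zeros, and write $w_\xi(\sigma)=w_\xi(\sigma^0)$. If $\sigma\subseteq x$, then $w_\xi(\sigma)$ is an initial segment of $w_\xi(x)$. In particular, $\sigma\subseteq x\in T_P$ implies $\sigma^0\in T_P$.

For a stem $\sigma$ and a finite $H\subseteq\omega_3$, let
$$[\sigma,H]=\{x\in\Omega:\sigma\subseteq x,\text{ and }x=0\text{ on }D_\xi\setminus\operatorname{dom}\sigma\text{ for all }\xi\in H\}.$$
On this compact set, $w_\xi$ has the constant value $w_\xi(\sigma)$ for each $\xi\in H$. If $[\sigma,H]$ and $[\tau,H']$ meet, their intersection is $[\sigma\cup\tau,H\cup H']$.

For a closed $T\subseteq\Omega$ and a finite $S\subseteq\omega_3$, let $T(S)$ be the set $T$ with the topology whose basic open sets are the sets $T\cap[\sigma,H]$ with $H\cap S=\emptyset$. This refines the usual topology, so traces of Borel subsets of $\Omega$ have the Baire property in $T(S)$. A decreasing sequence of nonempty basic sets has nonempty intersection, by compactness in $\Omega$. Hence $T(S)$ is a Baire space.

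Fix for the moment a team $Q$ and $\xi\notin Q$, and let $S=\{\xi\}\cup Q$. The space $T_Q(S)$ satisfies the countable chain condition. [In case I there are only countably many stems, and all nonempty basic sets with stem $\sigma$ contain $\sigma^0$. In case II the space is a product of second countable spaces, one for the coordinates in $S\times\omega$ and one for each $D_\eta$ with $\eta\notin S$.]

In $T_Q(S)$, choose open sets $V^{\xi,Q}_{j,a}$ and dense open sets $O_n$ $(n<\omega)$ such that, with $G^{\xi,Q}=\bigcap_nO_n$,
$$B^{\xi,Q}_{j,a}\cap G^{\xi,Q}=V^{\xi,Q}_{j,a}\cap G^{\xi,Q}\qquad(j<\omega,\ a<10).\tag{2}$$
For each $j$, the set $\bigcup_aV^{\xi,Q}_{j,a}$ contains $G^{\xi,Q}$ and is therefore dense. By the chain condition, there are countable families $\mathcal O^{\xi,Q}_n$ and $\mathcal V^{\xi,Q}_j$ of pairs $(\tau,H)$, with $H\cap S=\emptyset$, such that:

- for each family, the corresponding basic sets $T_Q\cap[\tau,H]$ have dense union in $T_Q(S)$;
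- each basic set from $\mathcal O^{\xi,Q}_n$ is contained in $O_n$;
- each basic set from $\mathcal V^{\xi,Q}_j$ is contained in $V^{\xi,Q}_{j,a}$ for some $a$.

Let $\Phi(\xi,Q)$ be the union of all the sets $H$ occurring in these families. It is a countable subset of $\omega_3\setminus S$.

The teams will be chosen by means of the following variant of Kuratowski's free set theorem. The connection between free sets and families of linear orders is due to Gillibert and Wehrung **[GW 11]**. We include a proof of the case we need.

**2.7 Fact** *Let $\Psi$ assign a countable subset of $\omega_3$ to each finite subset of $\omega_3$. Let $F$ be a finite set with three linear orders. Then there is an injection $e\colon F\to\omega_3$ such that $e(u)\notin\Psi(e[S])$ whenever $S\subseteq F$ and, in at least one of the orders, $u$ is strictly above all members of $S$.*

**Proof** Replace $\omega_3$ by $\omega_1\times\omega_2\times\omega_3$. We define $e=(e_1,e_2,e_3)$, beginning with $e_3$.

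Choose distinct values $e_3(u)$ by recursion along the third order. If $R$ is the set of values already chosen, let $e_3(u)$ avoid the third coordinates of all points of all the sets $\Psi(S')$, for finite $S'\subseteq\omega_1\times\omega_2\times R$. At most $\aleph_2$ values are excluded.

Next choose $e_2(u)$ by recursion along the second order. Avoid the second coordinates arising from finite $S'\subseteq\omega_1\times R\times e_3[F]$, where $R$ is now the set of earlier values of $e_2$. At most $\aleph_1$ values are excluded.

Finally choose $e_1(u)$ along the first order. Avoid the first coordinates arising from $S'\subseteq R\times e_2[F]\times e_3[F]$, where $R$ is the set of earlier values of $e_1$. Only countably many values are excluded.

If $u$ is above $S$ in one of the orders, then the corresponding coordinate of $e(u)$ shows that $e(u)\notin\Psi(e[S])$. ∎

Apply this with $\Psi(S)$ the union of the finitely many sets $\Phi(\xi,Q)$ for which $S=\{\xi\}\cup Q$. Take nine symbols, grouped as $P_i=(\alpha_i,\beta_i,\gamma_i)$ for $i<3$, and order them as in Condorcet's voting paradox:
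$$P_{i+2}\ <_i\ \beta_{i+1}<_i\alpha_{i+1}<_i\gamma_{i+1}\ <_i\ \alpha_i<_i\beta_i<_i\gamma_i.$$
The order within the bottom group is immaterial. Then:

- $\beta_i$ and $\gamma_i$ are above $\{\alpha_i\}\cup P_{i+1}$ in $<_i$;
- $\alpha_i$ and $\gamma_i$ are above $\{\beta_i\}\cup P_{i+1}$ in $<_{i+2}$;
- the members of $P_{i+2}$ are above $P_i\cup P_{i+1}$ in $<_{i+2}$.

Identify the symbols with their images in $\omega_3$, and let $F=P_0\cup P_1\cup P_2$. Since $\Phi(\xi,Q)$ is disjoint from $\{\xi\}\cup Q$, we obtain
$$F\cap\Phi(\xi,P_{i+1})=\emptyset\qquad(i<3,\ \xi\in\{\alpha_i,\beta_i\}).\tag{3}$$
We will show that these teams are as required.

Let $T=T_{P_0}\cap T_{P_1}\cap T_{P_2}$. A *condition* is a pair $(\sigma,H)$ with $\sigma^0\in T$ and $H\cap F=\emptyset$. The conditions give exactly the nonempty basic sets of $T(F)$. Say that $(\sigma',H')$ *extends* $(\sigma,H)$ if $\sigma\subseteq\sigma'$ and $[\sigma',H']\subseteq[\sigma,H]$.

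Given a condition $(\sigma,H)$ and $\xi\in F$, we can append any prescribed letter to $w_\xi(\sigma)$ without changing the other eight words. To do so, choose $l\in D_\xi\setminus\operatorname{dom}\sigma$ which has that label and belongs to no $D_\eta$ with $\eta\in(F\cup H)\setminus\{\xi\}$. Extend $\sigma$ to a stem $\sigma'$ with value 1 at $l$ and value 0 at all other new coordinates. Provided the three triples of words remain lawful, $(\sigma',H)$ is a condition extending $(\sigma,H)$. So each of the steps in (L1) can be carried out by extending a condition.

The next claim is the place where (3) is used. Its idea, meeting a dense set while leaving certain codes untouched, comes from Kumabe–Slaman forcing (see **[SS 99]**).

**2.8 Claim** *Let $i<3$, $\xi\in\{\alpha_i,\beta_i\}$ and $Q=P_{i+1}$. Let $\mathcal C$ be one of the families $\mathcal O_n^{\xi,Q}$, $\mathcal V_j^{\xi,Q}$. Then every condition $(\sigma,H)$ extends to a condition $(\sigma',H')$ such that $w_{\gamma_i}(\sigma')=w_{\gamma_i}(\sigma)$ and $[\sigma',H']\subseteq[\tau,H_1]$ for some $(\tau,H_1)\in\mathcal C$.*

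**Proof of claim** By (L1) we may first lengthen the shorter of $w_{\alpha_i}(\sigma)$ and $w_{\beta_i}(\sigma)$, and so assume that they have equal length. Let $S=\{\xi\}\cup Q$. The set
$$T_Q\cap[\sigma,H\cup(F\setminus S)]$$
is open in $T_Q(S)$ and contains $\sigma^0$. Hence it has a point $x$ in common with $[\tau,H_1]$ for some $(\tau,H_1)\in\mathcal C$.

Put $\sigma'=\sigma\cup\tau$ and $H'=H\cup H_1$. Then $[\sigma',H']=[\sigma,H]\cap[\tau,H_1]$, and $H'\cap F=\emptyset$ by (3). Since $\sigma\subseteq\sigma'\subseteq x$, we have $w_\eta(\sigma')=w_\eta(\sigma)$ for all $\eta\in F\setminus S$, and in particular for $\eta=\gamma_i$.

It remains to check that $(\sigma')^0\in T$. The words of $Q$ are lawful because $x\in T_Q$. The words of $P_{i+2}$ have not changed. Among the words of $P_i$ only $w_\xi$ can have changed, so (L2) applies. ∎

**2.9 Proof of conditions (A) and (B) of main claim 2.5**

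Claim 2.8, applied to the families $\mathcal O_n^{\xi,P_{i+1}}$, shows that $T\cap G^{\xi,P_{i+1}}$ is comeager in $T(F)$ for each $i<3$ and $\xi\in\{\alpha_i,\beta_i\}$. Also, $T(F)$ has no isolated points, since by (L1) there is always more than one letter which can be appended to $w_{\gamma_0}$. Thus $Z\cap T$ is meager in $T(F)$.

The sets $X_i\cap T$ have the Baire property and cover the nonempty Baire space $T(F)$. So there are $i<3$ and a condition $(\sigma,H)$ such that $X_i$ is comeager in $T\cap[\sigma,H]$. Let $Q=P_{i+1}$ and $j=|w_{\gamma_i}(\sigma)|$.

Apply claim 2.8 first to $\mathcal V_j^{\alpha_i,Q}$ and then to $\mathcal V_j^{\beta_i,Q}$. We get an extension $(\sigma',H')$ and $a,b<10$ such that
$$T\cap[\sigma',H']\subseteq V^{\alpha_i,Q}_{j,a}\cap V^{\beta_i,Q}_{j,b},$$
while $w_{\gamma_i}(\sigma')$ still has length $j$.

Let $k=|w_{\alpha_i}(\sigma')|$. Using (L1), append to $w_{\gamma_i}$ the letter coding $(k,a,b)$. Then lengthen the three words of $Q$ until their lengths exceed $\max(j,k)$. In the resulting basic open subset of $T(F)$, choose a point
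$$x\in\bigl(X_i\cap G^{\alpha_i,Q}\cap G^{\beta_i,Q}\bigr)\setminus Z.$$
Condition (B) holds by construction, and (A) follows from (2). This proves the main claim and the main lemma. ∎

**2.10 Proof of lemma 2.3**

Let $K=2^\omega$. Give $Y=K^A$ its usual product measure, and let $\mathfrak A$ be the measure algebra. We use Kakutani's theorem that every Borel subset of $K^A$ or of $[0,1]^A$ lies between two Baire sets of equal measure (see **[F**, 415E**]**). In particular, the Borel and the Baire sets give the same measure algebra.

A *kernel* is a family $\langle\mu_y:y\in Y\rangle$ of finitely additive real-valued functions on $\mathfrak A$ such that:

- for some constant $M$, we have $|\mu_y(a)|\leq M$ for all $y$ and $a$;
- for each $a\in\mathfrak A$, the function $y\mapsto\mu_y(a)$ is Borel and equals $\chi_a$ a.e.

Coordinatewise binary expansion is a continuous map $\varphi\colon Y\to[0,1]^A$ which induces an isomorphism of the measure algebras. So a bounded lifting $\rho$ gives a kernel, by $\mu_y(a)=\rho(\chi_E)(\varphi(y))$, where $\varphi^{-1}(E)$ represents $a$.

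We first make the kernel Baire measurable. A *face* is a set $[z]=\{y\in Y:z\subseteq y\}$, where $z$ is a function from a countable subset of $A$ into $K$. Call a set *thin* if every face contains a face disjoint from it. The intersection of a decreasing sequence of faces is a face, so the thin sets form a $\sigma$-ideal. Every nonempty Baire set contains a face, so a thin Baire set is empty.

The next fact is a variant of Efimov's theorem on closures of unions of $G_\delta$ sets in Cantor cubes.

**2.11 Fact** *Every bounded Borel function on $Y$ agrees with a Baire measurable function outside a thin set.*

**Proof** It suffices to show that each open set $U$ differs from a Baire set by a thin set. The statement then extends to Borel sets, to simple functions, and to their limits.

Let $q,q'$ range over finite partial functions from $A\times\omega$ to 2. Write $[q]$ for the corresponding clopen set and $q|J$ for the restriction of $q$ to $J\times\omega$. Call $q$ *persistent* if, for every countable $J\subseteq A$ with $\operatorname{dom}q\subseteq J\times\omega$, there is $q'$ with $[q']\subseteq U$ and $q'|J=q$. For each non-persistent $q$, choose a set $J_q$ witnessing the failure.

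Take a countable $J$ which includes $J_q$ for every non-persistent $q$ with domain in $J\times\omega$. If $[q']\subseteq U$, then $q=q'|J$ is persistent, since otherwise $q'|J_q=q$ would contradict the choice of $J_q$. Let
$$U'=\bigcup\{[q'|J]:[q']\subseteq U\}.$$
This is a Baire set containing $U$.

Consider any face $[z]$, shrunk so that $J\subseteq\operatorname{dom}z$. Either $[z]$ misses $U'$, or $[z]\subseteq[q]$ for a persistent $q$ with domain in $J\times\omega$. In the second case there is $q'$ with $[q']\subseteq U$ and $q'|\operatorname{dom}z=q$. Then $[z]\cap[q']$ contains a face lying in $U$. Hence $U'\setminus U$ is thin. ∎

Replace each function $y\mapsto\mu_y(a)$ by a Baire measurable function as in fact 2.11. Each instance of additivity, or of the bound $M$, can fail only on a thin Baire set, and therefore holds everywhere. By Kakutani's theorem, the old function agreed with the characteristic function of a Baire representative of $a$ outside some Baire null set. So does the new function, because the exceptions outside that null set again form a thin Baire set. Thus we have a Baire measurable kernel.

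If $A'\subseteq A$, we can restrict the kernel to the measure algebra of $K^{A'}$ and integrate over the coordinates outside $A'$. By Fubini's theorem this gives a Baire measurable kernel on $K^{A'}$. We may therefore assume that $|A|=1$ in case I, and that $A=\omega_3$ in case II.

For a finite $J\subseteq A$, define
$$N_{J,n}(y)=\{y'\in Y:y'(\zeta)|n=y(\zeta)|n\text{ for all }\zeta\in J\},\qquad
\mu^J_y(a)=\lim_n\mu_y(a\cap N_{J,n}(y)).$$
The limit exists because the sets $N_{J,n}(y)$ decrease and $\mu_y$ has total variation at most $2M$. Each $\mu_y^J$ is finitely additive and bounded by $M$, and $y\mapsto\mu^J_y(a)$ is Baire measurable. For fixed $J$ there are only countably many sets $N_{J,n}(y)$, so
$$\mu_y^J(1)=1\quad\text{for a.e. }y.\tag{4}$$

Let $\delta=\varepsilon/4$. In each case we will find a finite $J$, an element $h\in\mathfrak A$, and continuous maps $e\colon\Omega\to Y$ and $r\colon Y\to\Omega$, such that $r\circ e$ is the identity and $\mu^J_{e(x)}(h)\geq1/2$ for all $x$.

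Given these, the system is defined as follows. Since $\Delta$ is dense, $U\cap\Delta\mapsto r^{-1}(U)$, for clopen $U\subseteq\Omega$, is a well-defined homomorphism from a subalgebra of $\mathcal P(\Delta)$ into $\mathfrak A$. Since $\mathfrak A$ is complete, Sikorski's extension theorem extends it to a homomorphism $\theta\colon\mathcal P(\Delta)\to\mathfrak A$. Put
$$p_x(E)=\frac{\mu^J_{e(x)}(h\cap\theta(E))}{\mu^J_{e(x)}(h)}.\tag{5}$$
Then (S1) holds. We must make the choices so that (S2) and (S3) hold too.

**2.12 Proof of lemma 2.3 in case I**

Here $Y=K$, and we take $J=A$. Let $c$ be the infimum of the numbers $t$ such that $\{y:\mu_y^J(a)>t\}$ is countable for every $a\in\mathfrak A$. Then $c$ itself has this property, and $1\leq c\leq M$ by (4).

Choose $h$ so that the Borel set $\{y:\mu^J_y(h)>c-\delta\}$ is uncountable. It contains a Cantor set $C$. Let $e\colon\Omega\to C$ be a homeomorphism. Every nonempty closed subset of $K$ is a retract of $K$, so $e^{-1}$ extends to a continuous $r\colon K\to\Omega$.

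For each $a\in\mathfrak A$ and all but countably many $y\in C$,
$$\mu^J_y(h\cap a)=\mu_y^J(h)-\mu_y^J(h\setminus a)\geq-\delta.$$
The denominator in (5) is at least $1/2$, so (S2) follows. If $U$ is a clopen neighborhood of $x$, then $r^{-1}(U)$ contains $N_{J,n}(e(x))$ for all large $n$. Hence $p_x(\Delta\setminus U)=0$, which gives (S3).

In this case the only properties of the null sets that we have used are that they form a $\sigma$-ideal, that their complements are uncountable, and that $\mathfrak A$ is complete. This justifies the second example in 1.4.

**2.13 Proof of lemma 2.3 in case II**

Here $Y=K^{\omega_3}$ and $\aleph_2^{\aleph_0}=\aleph_2$. Fix an integer $L>M/\delta$ and a sufficiently large regular $\lambda$. Choose elementary submodels $\mathcal M_1\subseteq\dots\subseteq\mathcal M_{L+1}$ of $H_\lambda$ and ordinals
$$\eta_t\in(\omega_3\cap\mathcal M_{t+1})\setminus\mathcal M_t\qquad(1\leq t\leq L),$$
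such that each model has size $\aleph_2$, is closed under countable sequences, includes $\omega_2$, and has the kernel as an element. Put $J_t=\{\eta_1,\dots,\eta_t\}$ and $J_0=\emptyset$. On a face, measure will mean the product measure on the free coordinates.

*Step 1: the choice of $h$.* The function $y\mapsto\mu_y^{J_L}(1)$ depends on a countable set $R$ of coordinates. By (4) and Fubini's theorem, it equals 1 a.e. on some face $[z_0]$ with $\operatorname{dom}z_0=R\cap\mathcal M_1$. Closure under countable sequences gives $z_0\in\mathcal M_1$. Let
$$c=\sup\{\mu_y(a):y\in[z_0],\ a\in\mathfrak A\}.$$
Since the kernel is Baire measurable, there are $h\in\mathfrak A$ and a face $[z_1]\subseteq[z_0]$ on which $\mu_y(h)>c-\delta$. By elementarity we may take $h,z_1\in\mathcal M_1$. Then $\operatorname{dom}z_1\cap R=\operatorname{dom}z_0$, so $\mu_y^{J_L}(1)=1$ a.e. on $[z_1]$ as well.

For $y\in[z_1]$, both $\mu_y(h\setminus a)$ and $\mu_y(h\cup a)$ are at most $c$. Therefore
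$$\mu_y(h\cap a)\geq-\delta,\qquad\mu_y(a\setminus h)\leq\delta\qquad(y\in[z_1],\ a\in\mathfrak A).\tag{6}$$

*Step 2: the choice of $J$.* Let $u_t(y)=\mu_y^{J_t}(h)$. The second inequality in (6) gives $u_L\geq1-\delta$ a.e. on $[z_1]$. The first, applied to $N_{J_t,n}(y)\setminus N_{J_L,n}(y)$, gives $u_t\geq u_L-\delta$ on $[z_1]$. Thus, a.e. on $[z_1]$, all the $u_t$ are at least $1/2$ and
$$\sum_{t=1}^L(u_{t-1}-u_t)=u_0-u_L\leq M<L\delta.$$
It follows that for some $t\geq1$ the Baire set
$$\{y\in[z_1]:u_{t-1}(y)\geq1/2\ \text{ and }\ u_t(y)\geq u_{t-1}(y)-\delta\}$$
has positive measure in $[z_1]$.

The coordinate $\eta_t$ is free in $[z_1]$. By Fubini's theorem there are a countable $z\supseteq z_1$ with $\eta_t\notin\operatorname{dom}z$, and a Cantor set $C\subseteq K$, such that this Baire set contains every $y\in[z]$ with $y(\eta_t)\in C$. Put $J=J_{t-1}$, and let $z^*$ be the restriction of $z$ to $\mathcal M_t$. Then $z_1\subseteq z^*$, and $J,h,z^*\in\mathcal M_t$.

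*Step 3: the choice of $e$ and $r$.* Call a triple $(\zeta,z',C')$ *suitable* if $[z']$ is a face with $z'\supseteq z^*$, $\zeta\in\omega_3\setminus\operatorname{dom}z'$, $C'\subseteq K$ is a Cantor set, and
$$\mu_y^J(h)\geq1/2,\qquad\mu_y^{J\cup\{\zeta\}}(h)\geq\mu_y^J(h)-\delta
\qquad\text{whenever }y\in[z']\text{ and }y(\zeta)\in C'.\tag{7}$$
Its *petal* is the set $\{\zeta\}\cup(\operatorname{dom}z'\setminus\operatorname{dom}z^*)$.

In $\mathcal M_t$ there is a maximal family of suitable triples with pairwise disjoint petals. If it had size at most $\aleph_2$, all its petals would be subsets of $\mathcal M_t$. We could then add to it the suitable triple $(\eta_t,z,C)$, whose petal misses $\mathcal M_t$. So there are suitable triples $(\zeta_\xi,z'_\xi,C_\xi)$, $\xi<\omega_3$, with pairwise disjoint petals.

Choose homeomorphisms $e_\xi\colon2^{D_\xi}\to C_\xi$ and continuous maps $r_\xi\colon K\to2^{D_\xi}$ extending their inverses. Let $e(x)$ be the point of $Y$ which extends every $z'_\xi$, has value $e_\xi(x|D_\xi)$ at each $\zeta_\xi$, and is zero at all remaining coordinates. Define $r$ by $r(y)|D_\xi=r_\xi(y(\zeta_\xi))$. These maps are continuous and $r\circ e$ is the identity. Each point $y=e(x)$ satisfies (6), and satisfies the inequalities in (7) for every $\zeta=\zeta_\xi$.

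In particular the denominator in (5) is at least $1/2$. Passing to the limit in (6) gives $p_x(E)\geq-2\delta$ for all $x$ and $E$, which proves (S2).

For (S3), let $U$ be a clopen neighborhood of $x$ depending only on $D_\xi$. Then $V=r^{-1}(U)$ is a neighborhood of $y=e(x)$ depending only on the coordinate $\zeta_\xi$. So for all large $n$,
$$N_{J\cup\{\zeta_\xi\},n}(y)\subseteq V\cap N_{J,n}(y).$$
Apply (6) to the difference of these two sets, pass to the limit, and use (7):
$$\mu_y^J(h\cap V)\geq\mu_y^{J\cup\{\zeta_\xi\}}(h)-\delta\geq\mu_y^J(h)-2\delta.$$
Hence $\mu_y^J(h\setminus V)\leq2\delta$, and $p_x(\Delta\setminus U)\leq4\delta=\varepsilon$. Lemma 2.3 is proved, and with it theorem 1.2. ∎
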